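\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Ball}{\mathbb{B}}
\newcommand{\Sph}{\mathbb{S}^{d-1}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\Tr}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\jap}[1]{\langle #1\rangle}

\title[Cercignani's Conjecture in Space and Time]{A Space-Time Version of Cercignani's Conjecture for Weak Solutions of the Boltzmann Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cercignani's conjecture, and its many particle version for Kac's model, were proposed in order to find a rate of relaxation for the Boltzmann equation. Both are false. We show that a linear entropy production inequality nevertheless holds for every DiPerna--Lions solution of the spatially inhomogeneous equation on the torus, for hard spheres, cutoff hard potentials and cutoff Maxwellian molecules. The entropy produced in one unit of time controls the square of a truncated Hellinger distance to the set of global Maxwellians, and the constant depends on the solution only through its initial mass, energy and entropy. This gives unconditional, time averaged, rates of relaxation for weak solutions with large data. For hard spheres and hard potentials we deduce that the entropy decays exponentially as soon as the local densities of mass and energy stay bounded. No regularity and no lower bound on the solution are assumed.
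\end{abstract}

\maketitle

\section{Introduction}\label{sec: introduction}
A dilute gas in the periodic box $\T^d=\R^d/\mathbb{Z}^d$, $d\geq2$, is described by the Boltzmann equation
\begin{equation}\label{eq: boltzmann}
\partial_t f+v\cdot\nabla_x f=Q(f,f)=\int_{\R^d\times\Sph}B\left(f'f_*'-ff_*\right)dv_*d\omega .
\end{equation}
Here $d\omega$ is the uniform probability measure on the sphere, and $f_*,f',f'_*$ are the values of $f(t,x,\cdot)$ at $v_*$ and at
\[
v'=\frac{v+v_*}{2}+\frac{|v-v_*|}{2}\,\omega,\qquad v_*'=\frac{v+v_*}{2}-\frac{|v-v_*|}{2}\,\omega .
\]
Denoting by $\vartheta$ the angle between $v-v_*$ and $\omega$, we assume throughout that
\begin{equation}\label{eq: kernel}
B=|v-v_*|^\gamma\, b(\cos\vartheta),\qquad 0\leq\gamma\leq1,\qquad 0<\inf b\leq\sup b<\infty .
\end{equation}
This includes hard spheres in three dimensions, as well as the kernel $B=1$. After a change of frame and units, the initial datum $f_0$ has mass $1$, momentum $0$ and $\iint f_0|v|^2dxdv=d$. A \emph{global Maxwellian} is a function $M(v)=\rho(2\pi\theta)^{-d/2}e^{-|v-u|^2/2\theta}$ with constant $\rho,\theta>0$ and $u\in\R^d$. We write $M_\theta$ when $\rho=1$ and $u=0$, and we set $\mu=M_1$. The relative entropy and the entropy production are
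\[
H(f|\mu)=\iint f\log\frac f\mu\,dxdv,\qquad
D(f)=\frac14\int B\left(f'f_*'-ff_*\right)\log\frac{f'f'_*}{ff_*}\,dvdv_*d\omega .
\]

The $H$ theorem suggests that the gas relaxes to a Maxwellian, but it doesn't say how fast. For the spatially homogeneous equation, Kac \cite{Kac} hoped to obtain a rate from an $N$ particle jump process, and Cercignani \cite{Cer} conjectured the linear inequality $D\geq cH$. Bobylev and Cercignani \cite{BC} disproved this inequality. Villani \cite{Villani} showed that it is almost true for smooth and suitably positive densities, and that for Kac's process it holds with the constant $2/(N-1)$. Einav proved that this dependence on $N$ is essentially unavoidable, first in one dimension \cite{Einav1} and then for the momentum conserving model \cite{Einav2}. The exact optimality of Villani's constant was recently established by Gao, Wang and Xia \cite{GWX}.

In our units, the counter example of \cite{Einav2} is generated by the mixture
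\begin{equation}\label{eq: mixture}
f_\delta=\delta M_{\frac1{2\delta}}+(1-\delta)M_{\frac1{2(1-\delta)}},
\end{equation}
in which a small fraction of the particles carries half of the energy. For $B=1$, its entropy production vanishes with $\delta$ while its relative entropy doesn't. However, $f_\delta$ does converge in $L^1$ to a Maxwellian, namely $M_{1/2}$. It is therefore still possible that the entropy production controls, linearly, the squared distance to the \emph{set} of Maxwellians. We will show that this is the case for the full equation (\ref{eq: boltzmann}).

The space variable brings two new difficulties. The first is that $D$ vanishes on Maxwellians whose parameters depend on $x$, so it has to be observed over an interval of time. The second is that for large data the only known global solutions are very weak.

\begin{definition}\label{def: solution}
Let $H(f_0|\mu)\leq H_0<\infty$. A \emph{DiPerna--Lions solution} is a non-negative $f\in C([0,\infty);L^1(\T^d\times\R^d))$ with $f(0)=f_0$ such that:
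\begin{enumerate}[(a)]
\item along almost every line $t\mapsto(t,x+tv,v)$ the gain and loss terms of $Q(f,f)$ are locally integrable, and $f$ is absolutely continuous with derivative $Q(f,f)$;
\item the total mass and momentum are conserved, and for every $t$
\[
\iint f(t)|v|^2\leq d,\qquad \iint f(t)\log f(t)+\int_0^t\!\!\int D(f)\,dxds\leq\iint f_0\log f_0 .
\]
\end{enumerate}
The entropy produced in one unit of time is denoted by
\[
\D(t)=\int_t^{t+1}\!\!\int_{\T^d}D(f)\,dxds .
\]
\end{definition}

Such solutions exist for every $f_0$, since the renormalized solutions of \cite{DL1,DL2} have these properties. Compactness arguments of Arkeryd \cite{Ark}, Desvillettes \cite{Des} and Lions \cite{Lions} show that they approach global Maxwellians along subsequences of times. To our knowledge, no rate of any kind is known for them.

The available rates for large data are conditional. Desvillettes and Villani \cite{DV} proved decay faster than any power of $t$ for solutions with a Gaussian lower bound whose moments and derivatives of all orders are bounded uniformly in time. For hard spheres, Gualdani, Mischler and Mouhot \cite{GMM} improved this to exponential decay under assumptions of the same type. Without angular cutoff, the required regularity follows from bounds on the local mass, energy and entropy (Imbert and Silvestre \cite{IS}), but the kernels (\ref{eq: kernel}) have no such smoothing effect. Recently He, Jiang, Kim, Lee and Park \cite{HJKLP} obtained exponential convergence for large data under a criterion on kinetic concentration, by way of weighted $L^\infty$ bounds and a Gaussian lower bound.

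Our main theorem requires nothing beyond Definition \ref{def: solution}. We write $\|\cdot\|$ for the norm of $L^2(\R^d_v)$, $\jap v=(1+|v|^2)^{1/2}$ and $\varrho(t,x)=\int f\jap v^\gamma dv$.

\begin{theorem}\label{thm: main}
There exists a constant $C$, depending only on $d$, $B$ and $H_0$, such that for every DiPerna--Lions solution and every $t\geq0$ there is a global Maxwellian $M$ with
\begin{equation}\label{eq: main}
\left(\int_t^{t+1}\!\!\int_{\T^d}\min\left\{1,\big\|\sqrt f-\sqrt M\big\|\right\}dxds\right)^2\leq C\,\D(t).
\end{equation}
More generally, let $1\leq q\leq\infty$ and $\frac1p=\frac12+\frac1{2q}$. Then there is a global Maxwellian $M$ with
\begin{equation}\label{eq: main q}
\left\|\min\left\{1,\big\|\sqrt f-\sqrt M\big\|\right\}\right\|_{L^p([t,t+1]\times\T^d)}^2\leq C_q\,\|\varrho\|_{L^q([t,t+1]\times\T^d)}\,\D(t).
\end{equation}
The parameters of $M$ lie in a compact set that depends only on $d$ and $H_0$.
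\end{theorem}

Since the total entropy production is at most $H_0$, we obtain rates.

\begin{corollary}\label{cor: unconditional}
Every DiPerna--Lions solution satisfies, for $T\geq1$ and $t\geq0$,
\begin{equation}\label{eq: mean rate}
\frac1T\int_0^T\inf_M\int_{\T^d}\min\left\{1,\big\|\sqrt{f(s)}-\sqrt M\big\|\right\}dx\,ds\leq\frac C{\sqrt T},
\end{equation}
\begin{equation}\label{eq: log rate}
\inf_M\|f(t)-M\|_{L^1(\T^d\times\R^d)}\leq\frac C{\log\left(2+1/\D(t)\right)},
\end{equation}
where the infima are over global Maxwellians and $C=C(d,B,H_0)$. In particular, the total time that $f$ spends at $L^1$ distance more than $\eta$ from the global Maxwellians is at most $Ce^{C/\eta}$.
\end{corollary}

Theorem \ref{thm: main} also removes regularity from the conditional theory.

\begin{theorem}\label{thm: exponential}
Let $\gamma>0$ and let $f$ be a DiPerna--Lions solution such that
\begin{equation}\label{eq: A}
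\int_{\R^d}f(t,x,v)\jap v^2dv\leq A\qquad\text{for almost every }(t,x).
\end{equation}
Then there exist $C,\lambda>0$, depending only on $d$, $B$, $H_0$ and $A$, such that
\[
H(f(t)|\mu)\leq Ce^{-\lambda t}\qquad\text{for all }t\geq0 .
\]
\end{theorem}

In Theorem \ref{thm: exponential} the solution may be unbounded, and the datum may contain vacuum and have no moment beyond the energy. If we only have integral bounds, we recover the conclusion of \cite{DV} without derivatives or lower bounds.

\begin{corollary}\label{cor: algebraic}
Let $f$ be a DiPerna--Lions solution that conserves energy and satisfies the entropy inequality between any two times. If $\sup_t\iint(f^r+|v|^kf)<\infty$ for some $r>1$ and $k>2$, then $H(f(t)|\mu)=O(t^{-\alpha})$ with $\alpha=\alpha(d,r,k)>0$. Moreover, $\alpha\to\infty$ as $r,k\to\infty$.
\end{corollary}

\begin{remark}
The Maxwellian in (\ref{eq: main}) can't be replaced by $\mu$ in general. When $B=1$ the operator $Q$ is bounded and bilinear on $L^1(\R^d)$. The solution starting from (\ref{eq: mixture}) thus stays within $C\delta e^{Ct}$ of $M_{1/2}$, while $H(f_\delta|\mu)$ is bounded uniformly in $\delta$. This would contradict (\ref{eq: mean rate}) with $M=\mu$.
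\end{remark}

The idea of the proof is to work with $\sqrt f$ and to use no local conservation law, as those of momentum and energy aren't known for weak solutions. The entropy production bounds the variation of $\sqrt f$ along lines. Where $f(t,x,\cdot)$ is close to $M$ in the Hellinger distance, it also bounds the non-hydrodynamic part of $\sqrt f-\sqrt M$, up to a quadratic error. The difficulty lies in the remaining points $(t,x)$, where the gas may be arbitrarily dense, hot or empty. We show that at such a point either a fixed amount of entropy is produced, or $f$ differs from $M$ on a set of velocities of fixed measure (Lemma \ref{lem: visible}). In the second case the discrepancy is carried away along many lines, and dispersion makes the set of these points superlinearly small.

Several ingredients are borrowed. The square root renormalization is used in the same way in the theory of hydrodynamic limits \cite{GSR}. Coercivity over a time interval, proved by compactness, is used for the linearized equation by Guo \cite{Guo}. The passage from a qualitative statement to a linear inequality through the best approximating Maxwellian follows the pattern of Bianchi and Egnell \cite{BE}.

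Section \ref{sec: preliminaries} collects facts about collisions and free transport. Section \ref{sec: approximation} contains the approximation theorem for $\sqrt f$, which is used in Section \ref{sec: main} to prove the results above. Section \ref{sec: final} describes what remains open, and the Appendix contains the proof of a compactness lemma.

\section{Preliminaries}\label{sec: preliminaries}
Let $\Ball_R$ be the centred ball of radius $R$ in $\R^d$ and let $\Omega=[0,1]\times\T^d$. We denote by $\I$ the span of $1,v_1,\dots,v_d,|v|^2$, with a fixed norm $|\cdot|_\I$, and we write $\Delta\varphi=\varphi'+\varphi'_*-\varphi-\varphi_*$. We will often exchange the pre and post collision velocities, which preserves both $B$ and $dvdv_*d\omega$.

Among densities of unit mass and energy at most $d$, the functional $\iint f\log f$ is minimized by $\mu$. Definition \ref{def: solution} and the bound $f\log^-f\leq|v|f+e^{-|v|}$ thus give $H(f(t)|\mu)\leq H_0$ and
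\begin{equation}\label{eq: a priori}
\sup_t\iint f\left(|v|^2+|\log f|\right)\leq C_0,\qquad\int_0^\infty\!\!\int D(f)\,dxdt\leq H_0,
\end{equation}
with $C_0=C_0(d,H_0)$. The global Maxwellians of unit mass that satisfy the first bound form a set $\K_0$ which is compact in the parameters $(\rho,u,\theta)$. We fix a compact neighbourhood $\K$ of $\K_0$ among all global Maxwellians. Constants $c,C>0$ may depend on $d$, $B$, $H_0$ and $q$, and are uniform over $M\in\K$.

\subsection{Collisions}
\begin{lemma}\label{lem: geometry}
\begin{enumerate}[(i)]
\item Fix $v$ and draw $(v_*,\omega)$ uniformly from $\Ball_1\times\Sph$. Then $\mathbb P(|v-v_*|<\frac14)\leq\frac1{16}$, and for every Borel set $E\subset\R^d$
\[
\mathbb P(v'\in E)=\mathbb P(v_*'\in E)\leq C|E|^{1/3}.
\]
\item For fixed $v,v_*$, the set of $\omega$ with $|v_*'|\leq1$ has measure at most $C/|v-v_*|$.
\item Let $\tau=|\omega\cdot n|$, where $n$ is a unit vector parallel to $v+v_*$. Then
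\[
\frac{1-\tau}2\left(|v|^2+|v_*|^2\right)\leq|v'|^2,\ |v_*'|^2\leq\frac{1+\tau}2\left(|v|^2+|v_*|^2\right).
\]
\end{enumerate}
\end{lemma}
\begin{proof}
The first claim of (i) is a comparison of volumes. Let $z=v_*-v$. For fixed $\omega$, the map $z\mapsto y=v'-v=(z+|z|\omega)/2$ has Jacobian $2^{-d}(1+\omega\cdot z/|z|)$. It is injective where $y\neq0$, since $|z|=|y|^2/(y\cdot\omega)$. Separating the event $1+\omega\cdot z/|z|<s$ gives $\mathbb P(v'\in E)\leq C\sqrt s+C|E|/s$, and we take $s=|E|^{2/3}$. Changing $\omega$ to $-\omega$ exchanges $v'$ and $v_*'$.

Part (ii) holds because $v_*'$ is uniform on a sphere of diameter $|v-v_*|$. Part (iii) follows from
\[
2|v'|^2=|v|^2+|v_*|^2+|v-v_*|\,(v+v_*)\cdot\omega
\]
and $|v-v_*||v+v_*|\leq|v|^2+|v_*|^2$.
\end{proof}

We will quote two classical facts. The first is that a function $f\geq0$ with $\int f\jap v^2dv<\infty$ and $f'f'_*=ff_*$ almost everywhere is a Maxwellian or zero (see \cite{Lions,VReview}). The second is the spectral gap of the linearized collision operator, which holds for kernels that are bounded below at large relative velocities (Baranger and Mouhot \cite{BM}): for $\varphi\in L^2(Mdv)$,
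\begin{equation}\label{eq: gap}
\int\min\{1,|v-v_*|\}\,MM_*(\Delta\varphi)^2\,dvdv_*d\omega\geq c\inf_{\psi\in\I}\int(\varphi-\psi)^2M\,dv .
\end{equation}
By translation and scaling, the constant is uniform over $\K$.

\subsection{Free Transport}
For a function $\phi(x,v)$ we write $\Tr\phi(t,x,v)=\phi(x-tv,v)$. The next lemma is the basic velocity averaging estimate of \cite{GLPS}.

\begin{lemma}\label{lem: averaging}
Let $\phi\in L^2(\T^d\times\Ball_R)$ and $F=\int_{\Ball_R}\Tr\phi\,dv$. Then
\[
\|F\|_{L^2([0,1];H^{1/2}(\T^d))}+\|F\|_{L^{2+2/d}(\Omega)}\leq C_R\|\phi\|_{L^2}.
\]
\end{lemma}
\begin{proof}
The Fourier coefficients in $x$ are $\widehat F(t,k)=\int e^{-2\pi itk\cdot v}\widehat\phi(k,v)dv$. For $k\neq0$, Plancherel's theorem in the direction of $k$ and the Cauchy--Schwarz inequality in the other directions give $\int_\R|\widehat F(t,k)|^2dt\leq C_R|k|^{-1}\|\widehat\phi(k,\cdot)\|^2$. Together with $\|F(t)\|_{L^2}\leq C_R\|\phi\|_{L^2}$, this proves the first bound. The second follows by integrating in time the Gagliardo--Nirenberg inequality $\|F\|^{2+2/d}_{L^{2+2/d}}\leq C\|F\|_{H^{1/2}}^2\|F\|_{L^2}^{2/d}$.
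\end{proof}

We also need to know that a field of collision invariants which is almost freely transported is almost constant. It is important that this holds in $L^1$.

\begin{lemma}\label{lem: rigidity}
Let $1\leq p\leq2$, let $U\in L^p(\Omega;\I)$, and let $\overline U\in\I$ be its mean over $\Omega$. For every $\phi\in L^p(\T^d\times\Ball_1)$,
\[
\|U-\overline U\|_{L^p(\Omega;\I)}\leq C\|U-\Tr\phi\|_{L^p(\Omega\times\Ball_1)} .
\]
\end{lemma}
\begin{proof}
Subtracting $\overline U$ from both $U$ and $\phi$, we may assume that $\overline U=0$. Let $r=U-\Tr\phi$. Then
\begin{equation}\label{eq: two times}
U(t,x,v)-U(s,x+(s-t)v,v)=r(t,x,v)-r(s,x+(s-t)v,v).
\end{equation}
Write $U=\sum_jU_j(t,x)\chi_j(v)$ in a basis of $\I$, and choose $\chi_j^*\in C_c^\infty(\Ball_1)$ with $\int\chi_i\chi_j^*=\delta_{ij}$. Choose also $\zeta\in C^\infty([0,1]^2)$ that vanishes near the diagonal and satisfies $\int_0^1\zeta(t,s)ds=1$. Multiplying (\ref{eq: two times}) by $\zeta(t,s)\chi_j^*(v)$ and integrating in $(s,v)$, we find that
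\[
U_j(t,x)=\sum_i\int_0^1\!\!\int_{\R^d}\frac{\zeta(t,s)}{|s-t|^d}\,(\chi_i\chi_j^*)\Big(\frac{y-x}{s-t}\Big)U_i(s,y)\,dyds+E_j(t,x),
\]
with $\|E_j\|_{L^p}\leq C\|r\|_{L^p}$. The integral operator has a smooth kernel, so it is compact on $L^p(\Omega)$.

If the lemma were false, there would be a sequence with $\|U\|_{L^p}=1$, $\overline U=0$ and $\|r\|_{L^p}\to0$. By the last identity, a subsequence would converge in $L^p$ to a smooth $U=\alpha+\beta\cdot v+\sigma|v|^2$ with norm one, mean zero and $(\partial_t+v\cdot\nabla_x)U=0$. Comparing powers of $v$,
\[
\nabla\sigma=0,\qquad\nabla\beta+(\nabla\beta)^T=-2\partial_t\sigma\,\mathrm{Id},\qquad\partial_t\beta=-\nabla\alpha,\qquad\partial_t\alpha=0 .
\]
Integrating the second equation over $\T^d$ gives $\partial_t\sigma=0$. Then $\beta$ is affine and periodic in $x$, hence independent of $x$. Integrating the third equation gives $\partial_t\beta=0$, and so $\nabla\alpha=0$. Thus $U=\overline U=0$, a contradiction.
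\end{proof}

\section{The Square Root of the Solution and its Approximation}\label{sec: approximation}
In this section and in the Appendix we use only property (a), the unit mass and the first bound in (\ref{eq: a priori}). These are invariant under time translations, so we work on $\Omega$ and write $\D=\D(0)$. Let $g=\sqrt f$, $m=\sqrt M$ with $M\in\K$, and
\[
[g]=g'g'_*-gg_*,\qquad\Lambda(g)^2=\int\min\{1,|v-v_*|\}\,[g]^2\,dvdv_*d\omega .
\]
The inequality $(y^2-z^2)\log(y^2/z^2)\geq4(y-z)^2$ gives
\begin{equation}\label{eq: D controls}
D(f)\geq\int B\,[g]^2\,dvdv_*d\omega\geq c\,\Lambda(g)^2 .
\end{equation}
We will measure the relative error by its truncation
\[
\xi=\max\left\{-\tfrac12,\min\left\{\tfrac12,\ \frac gm-1\right\}\right\}.
\]

\subsection{At a Fixed Point}
Here $g$ is any non-negative function in $L^2(\R^d)$. We denote by $\Pi$ the orthogonal projection of $L^2(\R^d)$ onto $m\I$.

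\begin{lemma}\label{lem: linearization}
With $h=g-m$ we have $\|h-\Pi h\|\leq C\left(\Lambda(g)+\|h\|^2\right)$.
\end{lemma}
\begin{proof}
Since $m'm'_*=mm_*$, we have $[g]=mm_*\Delta(h/m)+[h]$. The norm of $[h]$ in $L^2(dvdv_*d\omega)$ is at most $2\|h\|^2$. Now apply (\ref{eq: gap}) to $\varphi=h/m$.
\end{proof}

The next lemma shows that a deviation from $M$ which produces little entropy must be visible in $\xi$ on a fixed ball. No bound on the mass, energy or entropy of $g^2$ is assumed.

\begin{lemma}\label{lem: visible}
For every $\epsilon>0$ there exist $R\geq1$ and $\eta>0$ such that
\[
\Lambda(g)\leq\eta\quad\text{and}\quad\int_{\Ball_R}|\xi|\,dv\leq\eta\qquad\Longrightarrow\qquad\|g-m\|\leq\epsilon .
\]
\end{lemma}
\begin{proof}
We take $R\geq3$ large and $\eta$ small. The constants below depend on neither. Let $S=\{v\in\Ball_R:|\xi|\leq\sqrt\eta\}$. Then $|\Ball_R\setminus S|\leq\sqrt\eta$, and $|g-m|\leq\sqrt\eta\,m$ on $S$. In particular, $g\leq C$ on $S$ and $g\geq c$ on $S\cap\Ball_1$.

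\emph{Bounded velocities.} Fix $v\in\Ball_{R-1}$ and draw $(v_*,\omega)$ as in Lemma \ref{lem: geometry}(i). Then $v',v'_*\in\Ball_R$. With probability at least $\frac12$ we have $v_*,v',v'_*\in S$ and $|v-v_*|\geq\frac14$, and on this event $g(v)^2\leq C(1+[g]^2)$. Hence
\[
g(v)^2\leq C+C\int\min\{1,|v-v_*|\}\,[g]^2\,dv_*d\omega .
\]
Integrating this over $\Ball_{R-1}\setminus S$, and using the definition of $S$ elsewhere, we get
\begin{equation}\label{eq: inner}
\int_{\Ball_{R-1}}(g-m)^2dv\leq C\sqrt\eta .
\end{equation}

\emph{Large velocities.} For $r\geq R-1$ let $N(r)=\int_{R-1<|v|\leq r}g^2dv$. We integrate the inequality $g^2g_*^2\leq2[g]^2+2(g'g'_*)^2$ over the set
\[
\left\{R-1<|v|\leq r,\quad v_*\in S\cap\Ball_1,\quad\tau\leq\tfrac12\right\}.
\]
The left hand side gives at least $cN(r)$. On this set $|v-v_*|\geq R-2\geq1$, and Lemma \ref{lem: geometry}(iii) shows that $|v'|^2,|v_*'|^2\leq\frac34(|v|^2+1)\leq r^2$. Exchanging the pre and post collision velocities, the integral of $(g'g'_*)^2$ is at most
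\[
\int_{\Ball_r\times\Ball_r\times\Sph}g^2g_*^2\,\one_{\{|v-v_*|\geq R-2,\ |v'_*|\leq1\}}\,dvdv_*d\omega\leq\frac CR\Big(\int_{\Ball_r}g^2dv\Big)^2,
\]
by Lemma \ref{lem: geometry}(ii). In view of (\ref{eq: inner}), we have shown that
\[
N(r)\leq C\eta^2+\frac CR\left(1+N(r)\right)^2 .
\]
For large $R$ and small $\eta$ this excludes the value $N(r)=1$. As $N$ is continuous and $N(R-1)=0$, we have $N<1$ everywhere, and therefore $N(\infty)\leq C(\eta^2+1/R)$. Altogether, $\|g-m\|^2\leq C(\sqrt\eta+1/R)$.
\end{proof}

\subsection{Along the Lines}
We return to the solution. Fix $q$ and $p$ as in Theorem \ref{thm: main} and set
\[
X(M)=\big\|\min\{1,\|g-m\|\}\big\|_{L^p(\Omega)},\qquad Y=\left(\|\varrho\|_{L^q(\Omega)}\D\right)^{1/2}.
\]
Since $\|\varrho\|_{L^q}\geq1$, inequality (\ref{eq: D controls}) gives $\|\Lambda(g)\|_{L^p(\Omega)}\leq CY$. The collision frequency $\nu=\int Bf_*\,dv_*d\omega$ satisfies $\nu\leq C\jap v^\gamma\varrho$.

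\begin{lemma}\label{lem: lines}
For $0<\kappa\leq1$ let $O_\kappa(x,v)$ be the oscillation of $t\mapsto\max\{\kappa,g(t,x+tv,v)\}$ on $[0,1]$. Then for $R\geq1$
\begin{equation}\label{eq: oscillation}
\|\min\{1,O_\kappa\}\|_{L^p(\T^d\times\Ball_R)}\leq CR^d\kappa^{-1/2}\,Y .
\end{equation}
In particular, with $\xi_0=\xi|_{t=0}$,
\begin{equation}\label{eq: xi transported}
\|\xi-\Tr\xi_0\|_{L^p(\Omega\times\Ball_R)}\leq C_RY .
\end{equation}
\end{lemma}
\begin{proof}
Let $j=\int B[g]^2dv_*d\omega$, so that $\|j\|_{L^1(\Omega\times\R^d)}\leq\D$. From $f'f'_*-ff_*=[g]^2+2gg_*[g]$ we get $|Q(f,f)|\leq j+2g\sqrt{\nu j}$. Where $g>\kappa$, the derivative of $g$ along a line is $Q(f,f)/2g$. Hence, with integrals taken along the line,
\[
\min\{1,O_\kappa\}\leq\int_0^1\sqrt{\nu j}\,dt+\min\Big\{1,\frac1\kappa\int_0^1j\,dt\Big\}\leq\int_0^1\sqrt{\nu j}\,dt+\Big(\frac1\kappa\int_0^1j\,dt\Big)^{1/2}.
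\]
H\"older's inequality, with $\frac1p=\frac12+\frac1{2q}$, gives (\ref{eq: oscillation}). Next choose $\kappa=\kappa(R)$ such that $m\geq2\kappa$ on $\Ball_R$. For $v\in\Ball_R$, $\xi$ is then a bounded Lipschitz function of $\max\{\kappa,g\}$, and (\ref{eq: xi transported}) follows.
\end{proof}

\subsection{The Approximation Theorem}
We now show that a good Maxwellian approximation can be improved, unless its error is already of order $Y$.

\begin{theorem}\label{thm: approximation}
Let $M\in\K$, $X=X(M)$ and $Y\leq1$. For every sufficiently small $\epsilon>0$ there exists $\psi\in\I$ with $|\psi|_\I\leq CX$ such that $Me^{2\psi}$ is a global Maxwellian and
\[
X\left(Me^{2\psi}\right)\leq C\epsilon X+C_\epsilon\left(Y+X^{1+1/d}\right).
\]
The constant $C$ doesn't depend on $\epsilon$.
\end{theorem}
\begin{proof}
Let $h=g-m$. We split $\Omega$ into the good set $\mathcal G=\{\|h\|\leq\epsilon\}$ and its complement $\mathcal B$.

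\emph{The bad set.} Take $R$ and $\eta$ from Lemma \ref{lem: visible}. At every point we have $\|\xi\|_{L^p(\Ball_R)}\leq C_\epsilon\min\{1,\|h\|\}$. Thus (\ref{eq: xi transported}) gives $\|\xi_0\|_{L^p(\T^d\times\Ball_R)}\leq C_\epsilon(X+Y)$, and the set
\[
E=\Big\{(x,v)\in\T^d\times\Ball_R:\ |\xi_0|>\frac\eta{3|\Ball_R|}\Big\}
\]
satisfies $|E|^{1/p}\leq C_\epsilon(X+Y)$. Since
\[
\int_{\Ball_R}|\xi|\,dv\leq\int_{\Ball_R}|\xi-\Tr\xi_0|\,dv+\int_{\Ball_R}\Tr\one_E\,dv+\frac\eta3,
\]
Lemma \ref{lem: visible} shows that at almost every point of $\mathcal B$ one of the following holds:
\[
\Lambda(g)>\eta,\qquad\int_{\Ball_R}|\xi-\Tr\xi_0|\,dv>\frac\eta3,\qquad\int_{\Ball_R}\Tr\one_E\,dv>\frac\eta3 .
\]
By Chebyshev's inequality, the first two hold on sets of measure at most $C_\epsilon Y^p$. By Lemma \ref{lem: averaging}, the third holds on a set of measure at most $C_\epsilon\|\one_E\|_{L^2}^{2+2/d}=C_\epsilon|E|^{1+1/d}$. Therefore
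\begin{equation}\label{eq: bad set}
|\mathcal B|^{1/p}\leq C_\epsilon\left(Y+X^{1+1/d}\right).
\end{equation}

\emph{The good set.} From now on the constants don't depend on $\epsilon$. Let $Z=Y+\epsilon X+|\mathcal B|^{1/p}$ and $U=\one_{\mathcal G}\,\Pi h/m$. Then $U$ takes values in $\I$ and $|U|_\I\leq C\one_{\mathcal G}\|h\|$. By Lemma \ref{lem: linearization},
\begin{equation}\label{eq: micro}
\big\|\one_{\mathcal G}\,\|h-mU\|\big\|_{L^p(\Omega)}\leq C(Y+\epsilon X).
\end{equation}
For small $\epsilon$ we have $|U|\leq\frac12$ on $\Ball_1$. Hence $|\xi-U|\leq|h/m-U|$ on $\mathcal G\times\Ball_1$, while $|\xi-U|\leq\frac12$ on $\mathcal B\times\Ball_1$. Combining this with (\ref{eq: micro}), and with (\ref{eq: xi transported}) for the unit ball, we find that $\|U-\Tr\xi_0\|_{L^p(\Omega\times\Ball_1)}\leq CZ$. Setting $\psi=\overline U$, Lemma \ref{lem: rigidity} yields
\[
\|U-\psi\|_{L^p(\Omega;\I)}\leq CZ .
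\]
Moreover, $|\psi|_\I\leq C\min\{\epsilon,X\}$. Thus $Me^{2\psi}$ is a global Maxwellian, and
\[
\|me^\psi-m-m\psi\|\leq C|\psi|_\I^2\leq C\epsilon X .
\]
On $\mathcal G$ we therefore have
\[
\|g-me^\psi\|\leq\|h-mU\|+C|U-\psi|_\I+C\epsilon X .
\]
Taking $L^p$ norms, and using the truncation at $1$ on $\mathcal B$, we get $X(Me^{2\psi})\leq CZ$. The result follows from (\ref{eq: bad set}).
\end{proof}

To start the argument we need a first approximation. It is provided by a uniform version of the results of \cite{Ark,Des,Lions}, which we prove in the Appendix.

\begin{lemma}\label{lem: compactness}
For every $\epsilon_0>0$ there exists $\delta_0>0$ such that $\D\leq\delta_0$ implies $X(M^0)\leq\epsilon_0$ for some $M^0\in\K_0$.
\end{lemma}

\section{The Main Results}\label{sec: main}
\subsection{The Space-Time Inequality}
\begin{proof}[Proof of Theorem \ref{thm: main}]
Since $\|\varrho\|_{L^1(\Omega)}\leq1+d$, inequality (\ref{eq: main}) is the case $q=1$ of (\ref{eq: main q}). Let $M$ minimize $X$ over $\K$. We must show that $X(M)\leq CY$. As $X\leq1$, we may assume that $Y$ is smaller than any fixed constant.

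Fix $\epsilon$ in Theorem \ref{thm: approximation} such that $C\epsilon\leq\frac14$, and let $\epsilon_0$ be small. Since $\D\leq Y^2$, Lemma \ref{lem: compactness} provides $M^0\in\K_0$ with $X(M)\leq X(M^0)\leq\epsilon_0$. By the triangle inequality, $\|\sqrt M-\sqrt{M^0}\|\leq2\epsilon_0$. The map $M\mapsto\sqrt M\in L^2$ is continuous and injective on the compact set $\K$, so the parameters of $M$ are close to those of $M^0$. As $|\psi|_\I\leq C\epsilon_0$, the Maxwellian $Me^{2\psi}$ belongs to $\K$ when $\epsilon_0$ is small. By minimality,
\[
X(M)\leq X\left(Me^{2\psi}\right)\leq\left(\tfrac14+C_\epsilon\epsilon_0^{1/d}\right)X(M)+C_\epsilon Y .
\]
Choosing $\epsilon_0$ with $C_\epsilon\epsilon_0^{1/d}\leq\frac14$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor: unconditional}]
By (\ref{eq: a priori}), both $\sum_{n\geq0}\D(n)$ and $\int_0^\infty\D(t)dt$ are at most $H_0$. Summing the square root of (\ref{eq: main}) over integer times and using the Cauchy--Schwarz inequality gives (\ref{eq: mean rate}).

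For (\ref{eq: log rate}) we translate time so that $t=0$. We may assume that $\D$ is small, and that it is positive, since the argument applies to any upper bound for $\D$. Along almost every line,
\[
\min\{1,|g(0)-m|\}\leq\min\{1,|g(s)-m|\}+\min\{1,O_\kappa\}+\kappa .
\]
We average over $s\in[0,1]$ and use (\ref{eq: main}), and (\ref{eq: oscillation}) with $q=1$ and $\kappa=\D^{1/4}$. This gives
\[
\int_{\T^d\times\Ball_R}\min\{1,|g(0)-m|\}\,dxdv\leq CR^d\D^{1/4}.
\]
Let $R\geq2$. On the set $\{|v|\leq R,\ f(0)\leq R\}$ we have $|f(0)-M|\leq CR\min\{1,|g(0)-m|\}$. By (\ref{eq: a priori}), the integral of $f(0)+M$ over the complement of this set is at most $C/\log R$. Thus
\[
\|f(0)-M\|_{L^1}\leq CR^{d+1}\D^{1/4}+\frac C{\log R},
\]
and we take $R=\D^{-1/(8d+8)}$. Finally, a distance larger than $\eta$ at time $t$ forces $\D(t)\geq e^{-C/\eta}$, and the set of such times has measure at most $H_0e^{C/\eta}$.
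\end{proof}

\subsection{Algebraic Decay of the Entropy}
We write $H(t)=H(f(t)|\mu)$ and record two facts. The mass, momentum and energy of a Maxwellian determine its square root smoothly. So, if $f$ has the same mass, momentum and energy as $\mu$, then
\begin{equation}\label{eq: identify}
\big\|\sqrt M-\sqrt\mu\big\|\leq C\iint|f-M|\jap v^2dxdv\qquad\text{for }M\in\K .
\end{equation}
Also, the elementary inequality $z\log z-z+1\leq C(\sqrt z-1)^2(1+\log^+z)$ gives
\begin{equation}\label{eq: entropy hellinger}
H(f|\mu)\leq C\iint\left(g-\sqrt\mu\right)^2\Big(1+\log^+\frac f\mu\Big)dxdv .
\end{equation}

\begin{proof}[Proof of Corollary \ref{cor: algebraic}]
By H\"older's inequality, $\iint f^q\jap v^\ell$ is bounded for $1<q<r$ and $\ell=k(r-q)/(r-1)$. If $\ell>q+d(q-1)$, then $\varrho^q\leq C\int f^q\jap v^\ell dv$. Thus $\varrho\in L^\infty_tL^q_x$ for some $q>1$, and $q$ can be taken to infinity with $r$ and $k$.

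Apply (\ref{eq: main q}). Both the measure of $\{\|g-m\|>1\}$ and the integral of $\|g-m\|^2$ over its complement are at most $C\D(t)^{q/(q+1)}$. Since $\|g-m\|^2\leq\varrho+C$, H\"older's inequality gives a time $s\in[t,t+1]$ at which
\[
\delta:=\iint(g(s)-m)^2dxdv\leq C\D(t)^{\frac{q-1}{q+1}} .
\]
We have $\|f(s)-M\|_{L^1}\leq C\sqrt\delta$. Interpolating with the $k$-th moment in (\ref{eq: identify}) gives $\iint(g(s)-\sqrt\mu)^2\leq C\delta^{1-2/k}$. Since $\iint(f+\mu)(1+\log^+(f/\mu))^{k/2}$ is bounded, (\ref{eq: entropy hellinger}) and H\"older's inequality then give $H(s)\leq C\delta^{(1-2/k)^2}$. We conclude that
\[
H(t+1)\leq C\left(H(t)-H(t+1)\right)^\beta,\qquad\beta=\frac{q-1}{q+1}\Big(1-\frac2k\Big)^2 ,
\]
which implies $H(t)=O(t^{-\beta/(1-\beta)})$.
\end{proof}

\subsection{Exponential Decay of the Entropy}
We now assume that $\gamma>0$ and that (\ref{eq: A}) holds, and we allow the constants to depend on $A$. The gain term $Q^+$ and the loss term $\nu f$ then belong to $L^\infty_{t,x}L^1_v$, and $\|g-m\|$ is bounded. Theorem \ref{thm: main} with $q=\infty$ reads
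\begin{equation}\label{eq: L2 version}
\int_t^{t+1}\!\!\int\|g-m\|^2dxds\leq C\D(t).
\end{equation}
By (\ref{eq: entropy hellinger}), the entropy can be much larger than the squared Hellinger distance for two reasons only: large values of $f$, and fast particles as in (\ref{eq: mixture}). The first is controlled by the entropy production, and the second by the dynamics. Both estimates need a lower bound on $f$, which we obtain from the gain term, as in \cite{Mouhot}.

\begin{lemma}\label{lem: no vacuum}
There exist $t_0,c,K>0$ such that for almost every $(t,x)$ with $t\geq t_0$ we have $f\geq c$ on at least half of $\Ball_1$, and
\begin{equation}\label{eq: coercivity}
\nu\geq c\jap v^\gamma,\qquad D(f)\geq c\int\jap v^\gamma f\log^+\frac fK\,dv .
\end{equation}
\end{lemma}
\begin{proof}
If $\|g-m\|\leq\epsilon$ at some point, then $g\geq m/2$ on $\Ball_2$ outside a set of measure $C\epsilon^2$. By Lemma \ref{lem: geometry}(i), we can fix $\epsilon$ so that $Q^+\geq c$ on all of $\Ball_1$ at such a point. We call these points good.

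Let $n$ be a large integer and $t\geq t_0=n+1$. There is an interval $I\subset[t-n-1,t-1]$ of length one in which the entropy produced is at most $H_0/n$. By (\ref{eq: L2 version}), the points of $I\times\T^d$ that aren't good have measure at most $C/n$. Draw $(s,v)$ uniformly from $I\times\Ball_1$. Since $t-s\geq1$, the point $(s,x-(t-s)v)$ has a density on $I\times\T^d$ that is bounded by a dimensional constant. We fix $n$ so that this point is good with probability at least $\frac34$. Then, for at least half of the $v\in\Ball_1$, at least half of the times $s\in I$ are good. For these velocities, Duhamel's formula gives
\[
f(t,x,v)\geq e^{-C(n+1)}\int_IQ^+(s,x-(t-s)v,v)\,ds\geq c .
\]

Now fix any $v$ and draw $(v_*,\omega)$ as in Lemma \ref{lem: geometry}(i). The set $\{f>K_1\}$ has measure at most $A/K_1$. So, for large $K_1$, with probability at least $\frac14$ we have
\[
f_*\geq c,\qquad|v-v_*|\geq\tfrac14,\qquad f',f'_*\leq K_1 .
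\]
On this event $B$ is bounded below by a multiple of $\jap v^\gamma$, which proves the bound on $\nu$. If also $f\geq K=2K_1^2/c$, then $ff_*\geq2f'f'_*$ and
\[
(ff_*-f'f'_*)\log\frac{ff_*}{f'f'_*}\geq\frac c2f\log\frac fK .
\]
This proves the bound on $D$.
\end{proof}

The next lemma adapts arguments from the homogeneous theory \cite{Lu,MW}.

\begin{lemma}\label{lem: conservation}
The energy is conserved, and $\D(t)\leq H(t)-H(t+1)$ for $t\geq t_0$. The function $H$ is non-increasing on $[t_0,\infty)$. For every $k>2$ there exist $t_k\geq t_0$ and $C_k$ such that $\iint f(t)\jap v^k\leq C_k$ for $t\geq t_k$.
\end{lemma}
\begin{proof}
\emph{Energy.} For bounded $\varphi(v)$, property (a) gives
\begin{equation}\label{eq: weak}
\frac d{dt}\iint f\varphi=\frac12\int Bff_*\,\Delta\varphi\;dvdv_*d\omega dx .
\end{equation}
Take $\varphi_n=\min\{|v|^2,n\}$. Since $\varphi_n(v')+\varphi_n(v'_*)\geq\min\{|v|^2+|v_*|^2,n\}$, we have
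\begin{equation}\label{eq: concave}
\Delta\varphi_n\geq-\min\{|v|^2,|v_*|^2\}\,\one_{\{|v|^2+|v_*|^2>n\}} .
\end{equation}
By (\ref{eq: A}) and dominated convergence, the contribution of the right hand side to (\ref{eq: weak}) tends to zero as $n\to\infty$. So the energy is at least $d$ at all times, and by (b) it equals $d$.

\emph{Entropy.} Let $\ell_n$ be the logarithm truncated to $[-n,n]$, and let $\beta_n(f)=\int_0^f\ell_n$. By (a) and symmetrization,
\[
\frac d{dt}\iint\beta_n(f)=-\frac14\int B\left(f'f'_*-ff_*\right)\Delta\ell_n(f)\;dvdv_*d\omega dx .
\]
Suppose that $f'f'_*>ff_*$. If $\min\{f,f_*\}\leq e^{-n}$, then $\ell_n(f)+\ell_n(f_*)\leq0$. Otherwise this sum is at most $\log(ff_*)\leq\log(f'f'_*)$. In both cases the negative part of the integrand is at most $2Bf'f'_*(|\log f'|+|\log f'_*|)$. The case $f'f'_*<ff_*$ is symmetric. The integral of this bound is at most $C\iint\jap v^\gamma f|\log f|$, which is locally integrable on $[t_0,\infty)$ by (\ref{eq: coercivity}), (\ref{eq: a priori}) and $f\log^-f\leq|v|f+e^{-|v|}$. Moreover, $\iint\beta_n(f)\to\iint(f\log f-f)$ at every time. Fatou's lemma now gives $H(t)+\int_s^t\!\int D\leq H(s)$ for $t_0\leq s\leq t$.

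\emph{Moments.} Let
\[
\Psi_n=\iint f(|v|^2-n)_+=d-\iint f\varphi_n,\qquad J_n=\iint f|v|^\gamma\one_{\{|v|^2>n\}} .
\]
Suppose that $n\geq2$, $|v|^2>4n$, $|v_*|\leq1$ and $\tau\leq\frac12$. By Lemma \ref{lem: geometry}(iii), $|v'|^2$ and $|v'_*|^2$ are then at least $n$, so $\Delta\varphi_n\geq n-1$. Using this, Lemma \ref{lem: no vacuum}, (\ref{eq: concave}) and (\ref{eq: A}) in (\ref{eq: weak}), we get
\begin{equation}\label{eq: tails}
\Psi_n(t)+cn\int_s^tJ_{4n}\leq\Psi_n(s)+C\int_s^tJ_{n/2},\qquad t_0\leq s\leq t .
\end{equation}
Assume that $\Psi_n\leq Cn^{-a}$ for all $n\geq1$ from some time $t_*\geq t_0$ on, as is the case for $a=0$. Since $J_n\leq2\Psi_{n/2}$, inequality (\ref{eq: tails}) gives $\int_s^{s+1}J_n\leq Cn^{-a-1}$ for $s\geq t_*$. From $\Psi_n\leq\int_n^\infty z^{-\gamma/2}J_z\,dz$ we deduce that $\int_s^{s+1}\Psi_n\leq Cn^{-a-\gamma/2}$. Averaging (\ref{eq: tails}) over $s\in[t-1,t]$ then gives $\Psi_n(t)\leq Cn^{-a-\gamma/2}$ for $t\geq t_*+1$. Finitely many steps bound any given moment.
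\end{proof}

Let $\mathsf h(t)^2=\int\|g-\sqrt\mu\|^2dx$. Once the fourth moment is bounded, the Cauchy--Schwarz inequality bounds the right hand side of (\ref{eq: identify}) by $C\|g-m\|_{L^2_{x,v}}$. So (\ref{eq: L2 version}) becomes
\begin{equation}\label{eq: L2 mu}
\int_t^{t+1}\mathsf h(s)^2ds\leq C\D(t),\qquad t\geq t_4 .
\end{equation}
Ordinary moments don't vanish at equilibrium. We measure the fast particles instead by a quantity that is quadratic near $\mu$ and linear far above it:
\[
W=\frac{(f-\mu)_+^2}{f}\,\one_{\{f>\mu\}},\qquad\mathcal W_k(t)=\iint W\jap v^kdxdv .
\]
Note that $W\leq f$ and $(g-\sqrt\mu)_+^2\leq W\leq4(g-\sqrt\mu)_+^2$.

\begin{lemma}\label{lem: fast particles}
There exists $k\geq4$ such that $\frac d{dt}\mathcal W_k\leq-c\,\mathcal W_k+C\mathsf h^2$ for almost every $t\geq t_{k+1}$.
\end{lemma}
\begin{proof}
In this proof, constants depend on $k$ only where indicated. Let $y=(f/\mu-1)_+$ and $\Phi(y)=y^2/(1+y)$, so that $W=\mu\Phi(y)$. Denoting the derivative of $\Phi$ by $\dot\Phi$, we have
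\[
\tfrac12\min\{y,y^2\}\leq\Phi\leq\min\{y,y^2\},\qquad0\leq\dot\Phi\leq1,\qquad\dot\Phi^2\leq8\Phi,\qquad\Phi\leq y\dot\Phi .
\]
Separating the cases $z\leq1$ and $z>1$, we find that
\begin{equation}\label{eq: young}
\dot\Phi(y)z\leq\epsilon\Phi(y)+C_\epsilon\Phi(z)\qquad\text{for all }y,z\geq0 .
\end{equation}
Let $w=\jap v^k$ and $|W|_\ell=\int W\jap v^\ell dv$. For $t\geq t_{k+1}$, the functions $wQ^+$ and $w\nu f$ are integrable, so $\frac d{dt}\mathcal W_k=\iint w\dot\Phi(y)Q(f,f)$. Let $\nu_\mu$ be the collision frequency of $\mu$. Where $f>\mu$,
\[
Q(f,f)\leq-\nu\mu y+\mu(\nu_\mu-\nu)+\int B\mu\mu_*\,z\;dv_*d\omega,\qquad z=y'+y'_*+y'y'_* .
\]
We multiply by $w\dot\Phi(y)$ and integrate in $v$.

By (\ref{eq: coercivity}), the first term gives at most $-c|W|_{k+\gamma}$. By (\ref{eq: A}) and the Cauchy--Schwarz inequality, $|\nu_\mu-\nu|\leq C\jap v^\gamma\|g-\sqrt\mu\|$. So the second term gives at most $\epsilon|W|_{k+\gamma}+C_{\epsilon,k}\|g-\sqrt\mu\|^2$.

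For the third term we use (\ref{eq: young}) and
\[
\Phi(z)\leq C\,\Phi(y')\left(1+\Phi(y'_*)\right)+C\,\Phi(y'_*)\left(1+\Phi(y')\right),
\]
which follows by separating the cases $\max\{y',y'_*\}\leq1$ and $\max\{y',y'_*\}>1$. Since $\mu\mu_*=\mu'\mu'_*$, this term gives at most
\[
C\epsilon|W|_{k+\gamma}+C_\epsilon\int B\,(w'+w'_*)\,W(\mu_*+W_*)\,dvdv_*d\omega .
\]
Lemma \ref{lem: geometry}(iii) yields Povzner's inequality in Bobylev's form \cite{Bob}:
\[
\int B\,(w'+w'_*)\,d\omega\leq\epsilon_k\left(\jap v^2+\jap{v_*}^2\right)^{\frac{k+\gamma}2},\qquad\epsilon_k=C\int\Big(\frac{1+\tau}2\Big)^{k/2}d\omega\underset{k\to\infty}{\longrightarrow}0 .
\]
We expand the power using $(a+a_*)^\ell\leq a^\ell+a_*^\ell+C_\ell(a^{\ell-1}a_*+aa_*^{\ell-1})$. As $|W|_2\leq A$, the collision integral above is at most $C\epsilon_k|W|_{k+\gamma}+C_k|W|_{k+\gamma-2}$.

We now choose $\epsilon$ small, and then $k$ large. This gives
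\[
\int w\dot\Phi(y)Q(f,f)\,dv\leq-\frac c2|W|_{k+\gamma}+C_k|W|_{k+\gamma-2}+C_k\|g-\sqrt\mu\|^2 .
\]
Finally, $C_k|W|_{k+\gamma-2}\leq\frac c4|W|_{k+\gamma}+C'_k|W|_0$ and $|W|_0\leq4\|g-\sqrt\mu\|^2$. Integration in $x$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: exponential}]
Fix $k$ as in Lemma \ref{lem: fast particles} and let $t_*=\max\{t_4,t_{k+1}\}$. We have $\log^+(f/\mu)\leq\log^+(f/K)+C\jap v^2$. Hence (\ref{eq: entropy hellinger}), the bounds on $W$ and (\ref{eq: coercivity}) give, for almost every $t\geq t_*$,
\[
H(t)\leq C\Big(\mathsf h(t)^2+\mathcal W_k(t)+\int D(f)\,dx\Big).
\]
We integrate this over $[t,t+1]$ and use Lemma \ref{lem: fast particles}, (\ref{eq: L2 mu}) and the monotonicity of $H$. For every $t\geq t_*$ we obtain
\[
H(t+1)\leq C\left(\D(t)+\mathcal W_k(t)\right),\qquad\mathcal W_k(t+1)\leq e^{-c}\,\mathcal W_k(t)+C\D(t).
\]
Let $L=H+\epsilon\mathcal W_k$ with $\epsilon C\leq\frac12$. By Lemma \ref{lem: conservation},
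\[
L(t)-L(t+1)\geq\tfrac12\D(t)+\epsilon\left(1-e^{-c}\right)\mathcal W_k(t)\geq c'L(t+1).
\]
Since $L(t_*)\leq C$, the sequence $L(t_*+n)$ decays geometrically. The result follows, because $H$ is non-increasing after $t_*$ and is at most $H_0$ before it.
\end{proof}

\section{Final Remarks}\label{sec: final}
The counter examples of \cite{BC,Einav1,Einav2} show that the entropy production doesn't see energy that is stored in few fast particles. Theorem \ref{thm: main} shows that it does see the bulk of the gas, with the linear dependence that Cercignani asked for. Lemma \ref{lem: fast particles} shows that for hard potentials, under (\ref{eq: A}), the dynamics removes the fast particles by itself.

Our unconditional results have clear limits. They measure the distance to the set of Maxwellians, their rates hold on average in time, and the constants aren't explicit, because Lemmas \ref{lem: rigidity} and \ref{lem: compactness} are proved by compactness. We leave the following questions open:
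\begin{itemize}
\item Does the temperature of the Maxwellian in (\ref{eq: main}) converge as $t\to\infty$ for every DiPerna--Lions solution? We have proved convergence to $\mu$ only under the assumptions of Theorem \ref{thm: exponential} or Corollary \ref{cor: algebraic}.
\item Is the logarithm in (\ref{eq: log rate}) necessary? It appears because the entropy bound allows a mass $\eta$ to occupy a volume $e^{-C/\eta}$. The question is how long such a cluster can survive.
\item Does (\ref{eq: main}) have an analogue, uniform in $N$, for Kac's particle system with free flight and short range collisions?
\item What remains true for soft potentials, without angular cutoff, or in a bounded domain?
\end{itemize}

\appendix
\section{Additional Proofs}
\begin{proof}[Proof of Lemma \ref{lem: compactness}]
Let $f_n=g_n^2$ be solutions on $[0,1]$ with $\D_n\to0$. It suffices to find a subsequence and a global Maxwellian $M$ such that $\|g_n-m\|\to0$ in measure on $\Omega$. Indeed, by (\ref{eq: a priori}) the $f_n(t)$ are uniformly integrable and tight, so $M$ then has unit mass, and $M\in\K_0$ by Fatou's lemma.

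\emph{The weak limit.} By (\ref{eq: oscillation}) with $q=1$ and $\kappa=\D_n^{1/4}+\frac1n$, the functions $g_n-\Tr(g_n(0))$ tend to zero locally in measure. By uniform integrability and tightness, they tend to zero in $L^2(\Omega\times\R^d)$. Along a subsequence, $g_n(0)\rightharpoonup\phi$ and $g_n\rightharpoonup g=\Tr\phi$ in $L^2$. The limit isn't zero, since for large $K$ half of the mass of $f_n(0)$ lies in $\{|v|\leq K,\ f_n(0)\leq K\}$, and so $\iint_{|v|\leq K}g_n(0)\geq1/(2\sqrt K)$.

For $\chi\in C_c(\R^d)$, the averages $\int g_n\chi\,dv$ converge strongly in $L^2(\Omega)$. To see this, replace $g_n$ by $\Tr(g_n(0))$. Each Fourier coefficient in $x$ then converges boundedly for every $t$, and Lemma \ref{lem: averaging} controls the high frequencies. Passing to a further subsequence, at almost every $(t,x)$ we have $\Lambda(g_n)\to0$, and $\int g_n\chi\to\int g\chi$ for all $\chi$ in a countable subset of $C_c(\R^d)$ that is dense in $L^2$.

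Let $N_n(t,x)=\int f_n(\jap v^2+|\log f_n|)dv$. By Fatou's lemma, $\liminf N_n<\infty$ almost everywhere. Fix such a point, and any subsequence along which $N_n(t,x)$ is bounded. Along it, $g_n\rightharpoonup g$ in $L^2_v$, and the $g_n^2$ are uniformly integrable and tight. In particular, $\int_{|v-v_*|<s}[g_n]^2$ is uniformly small for small $s$, so $\Lambda(g_n)\to0$ implies $\int[g_n]^2\to0$. The operator $\mathsf PF(v,v_*)=\int F(v',v'_*)d\omega$ is an orthogonal projection on $L^2(\R^{2d})$, and we have shown that
\begin{equation}\label{eq: almost invariant}
(\mathrm{Id}-\mathsf P)(g_n\otimes g_n)\to0\qquad\text{in }L^2(\R^{2d}).
\end{equation}
Since $g_n\otimes g_n\rightharpoonup g\otimes g$, it follows that $[g]=0$. Thus $g(t,x,\cdot)^2$ is a Maxwellian or zero.

\emph{The limit is a global Maxwellian.} The indicator function of $\{g>0\}$ depends only on $(t,x)$, and it is annihilated by $\partial_t+v\cdot\nabla_x$ for almost every $v$. It is therefore constant, and so $g>0$. Hence $U=\log g=\Tr(\log\phi)$ is a measurable function from $\Omega$ to $\I$.

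We claim that $U$ is bounded. Given $(t,x)$, draw $v$ uniformly from $\Ball_1$ and $s$ uniformly from $\{s\in[0,1]:|s-t|\geq\frac14\}$. The point $(s,x+(s-t)v)$ has a density on $\Omega$ that is bounded by a dimensional constant. So for large $K$, independent of $(t,x)$, it lies in $\{|U|_\I\leq K\}$ with probability at least $\frac12$. As $U$ is constant along lines, for almost every $(t,x)$ the polynomial $U(t,x,\cdot)$ is bounded by $CK$ on half of $\Ball_1$. This bounds its coefficients. Lemma \ref{lem: rigidity} now shows that $U$ is constant, so $g=m$ for a global Maxwellian $M$.

\emph{Strong convergence.} Return to a fixed point, and to a subsequence along which $N_n(t,x)$ is bounded. Let $r_n=g_n-m$, which converges weakly to zero. Pairing (\ref{eq: almost invariant}) with $r_n\otimes\one_{\Ball_1}$ gives
\[
\|r_n\|^2\int_{\Ball_1}m\,dv\leq C\big\|\mathsf P(r_n\otimes\one_{\Ball_1})\big\|_{L^2}+o(1),
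\]
and
\[
\big\|\mathsf P(r_n\otimes\one_{\Ball_1})\big\|_{L^2}^2=\int r_n(v)\Big(\int_{\Ball_1\times\Sph}r_n(v')\one_{\Ball_1}(v'_*)\,dv_*d\omega\Big)dv .
\]
Suppose first that the $r_n$ are uniformly bounded and supported in a fixed ball. By Lemma \ref{lem: geometry}(i), for each $v$ the inner integral pairs $r_n$ with a fixed $L^1$ function, so it tends to zero. By dominated convergence, so does the whole expression.

In general, let $\epsilon>0$. For large $K$, the functions $r_n^K=r_n\one_{\{|r_n|\leq K,\ |v|\leq K\}}$ satisfy $\|r_n-r_n^K\|\leq\epsilon$ for all $n$. Any weak limit $r^K$ of them therefore has norm at most $\epsilon$. The previous case applies to $r_n^K-r^K$, which is within $2\epsilon$ of $r_n$. We conclude that $\|r_n\|\to0$.

We have shown that $\one_{\{N_n\leq K\}}\|g_n-m\|\to0$ almost everywhere, for every $K$. Since $|\{N_n>K\}|\leq C/K$, convergence in measure follows.
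\end{proof}

\end{document}
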